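\documentclass[11pt]{article}

\usepackage[english]{babel}
\usepackage[margin=2.4cm]{geometry}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}{Fact}[subsection]

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\cl}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\begin{center}
{\LARGE\bf Closing lemma versus general density theorem\\[4pt] in Banach spaces}
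\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove the $C^1$ closing lemma in every Banach space: if a diffeomorphism and its inverse have bounded derivative, then a periodic point can be created near any non-wandering point by an arbitrarily $C^1$-small perturbation. No hyperbolicity, no compactness and no condition on the geometry of the space is required, and the number of iterates along which we perturb does not depend on the dimension. We then show that the main classical consequence of the closing lemma, the general density theorem, is false in Hilbert space. More precisely, there is an open set of diffeomorphisms of $\ell^2$ all of which have a non-wandering point with relatively compact orbit in a fixed open region, while a generic one has no periodic point in that region.
\end{abstract}

\section{Introduction}

This paper is about the relation between {\em recurrence} and {\em periodicity} in infinite dimensions. On a compact manifold this relation is governed by three theorems. Pugh's {\em closing lemma} \cite{Pugh1,Pugh2,PuRo} turns a non-wandering point into a periodic one by a $C^1$-small perturbation. His {\em general density theorem} \cite{Pugh2} deduces that, for a $C^1$-generic diffeomorphism, the periodic points are dense in the non-wandering set. Bonatti and Crovisier \cite{BoCr} showed that they are even dense in the chain recurrent set. Much of $C^1$ dynamics rests on these results (see the surveys \cite{AnZh,Cro}).

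In recent years the notions of differentiable dynamics have been carried over to Banach spaces, first for linear operators \cite{BePe,CiGoPu} and then for diffeomorphisms \cite{Tik}. The finite-dimensional picture does not always survive. For instance, L\'opez-Mart\'inez and Papathanasiou \cite{LoPa} used weighted shifts on trees to show that an operator need not be chain recurrent on its set of chain recurrent vectors. As for periodic points, the closest results that we know assume some hyperbolicity: they are dense in the chain recurrent set of a generalized hyperbolic diffeomorphism \cite[Theorem~11]{Tik}, and they exist for certain semiflows on Hilbert spaces with non-zero Lyapunov exponents \cite{LiYo}. The general problem is the following:

\begin{question}\label{Q:main}
Do the closing lemma and the general density theorem hold in Banach spaces?
\end{question}

Let $\Diff(X)$ be the set of $C^1$ diffeomorphisms $f$ of a real Banach space $X$ for which $Df$ and $D(f^{-1})$ are bounded, with the uniform $C^1$ topology. Our main result answers the first half of Question~\ref{Q:main} in the affirmative:

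\begin{theorem}\label{The:main}
Let $X$ be a Banach space, let $p$ be a non-wandering point of $f\in\Diff(X)$ and let $\eps>0$. There is $g\in\Diff(X)$ with $\|g-f\|_{C^1}<\eps$ that has a periodic point at distance less than $\eps$ from $p$, and such that $g-f$ is $C^\infty$ with finite-dimensional range. If $Df$ is uniformly continuous, then there is also $g\in\Diff(X)$ with $\|g-f\|_{C^1}<\eps$ for which $p$ itself is periodic.
\end{theorem}

The orbit of $p$ may be unbounded, the space may have no smooth bump function, and nothing is assumed about the spectrum of the derivative. The theorem applies, for example, to every vector of every invertible hypercyclic operator. The second half of Question~\ref{Q:main} has a negative answer:

\begin{theorem}\label{The:density}
There exist a non-empty open set $\Uc\subset\Diff(\ell^2)$ and an open set $W\subset\ell^2$ such that:
\begin{enumerate}[{\em(a)}]
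\item every $g\in\Uc$ has a non-wandering point in $W$ whose orbit is relatively compact;
\item the maps $g\in\Uc$ that have a periodic point in $W$ form a dense but meagre subset of $\Uc$.
\end{enumerate}
In particular, for a generic $g\in\Uc$ the periodic points are dense neither in the non-wandering set nor in the chain recurrent set.
\end{theorem}

Thus periodic orbits can always be created, but they cannot always be made to persist.

From Pugh we take the idea of spreading the perturbation over many iterates, and from Mai \cite{Mai} and Wen \cite{Wen} the reduction to a statement about a finite ordered set and a sequence of linear isomorphisms. The classical proofs of such statements rely on finite-dimensional linear algebra, and we replace this step by a dichotomy. We normalize the derivative at each time by the least distance between returns. If the normalized sequence is not uniformly expansive in the sense of Eisenberg and Hedlund \cite{EiHe}, then a single direction suffices to close an orbit. If it is, we find a contracted direction which is almost as slowly contracted as any other. Along it we push all the obstructing returns out of the way, and we put them back after they have been contracted. (Perturbations that are later undone also appear, for another purpose, in \cite{BoCrWi}.) The number of iterates used depends only on $\eps$ and on the bound for the derivatives. Theorem~\ref{The:density} combines a blender of Bonatti and D\'iaz \cite{BoDi1,BoDi2} with a bilateral weighted shift.

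In Section~\ref{Sec:notation} we fix the notation and formulate the finite problem, which is solved in Section~\ref{Sec:finite}. Theorem~\ref{The:main} is deduced in Section~\ref{Sec:closing}. Section~\ref{Sec:density} contains the proof of Theorem~\ref{The:density} and two open problems.

\section{Notation and background}\label{Sec:notation}

\subsection{Diffeomorphisms of Banach spaces}

All vector spaces are real. For a $C^1$ map $\varphi:X\longrightarrow X$ we write $\|\varphi\|_{C^1}:=\sup_x\|\varphi(x)\|+\sup_x\|D\varphi(x)\|$. The basic neighbourhoods of $f\in\Diff(X)$ are the balls $\{f+\varphi \ ; \ \|\varphi\|_{C^1}<\eps\}$. For small $\eps$ they are contained in $\Diff(X)$, since $f+\varphi=(I+\varphi\circ f^{-1})\circ f$. Hence $\Diff(X)$ is a Baire space. This is the setting of \cite{Tik}, except that $Df$ need not be uniformly continuous. A point is {\em non-wandering} for $f$ if each of its neighbourhoods $U$ meets $f^n(U)$ for some $n\geq1$. Non-wandering points are chain recurrent.

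\subsection{Closings of finite ordered sets}

Norms $\|\cdot\|_0,\dots,\|\cdot\|_N$ on a vector space $V$ are called {\em $L$-regular} if $L^{-1}\|\cdot\|_t\leq\|\cdot\|_{t+1}\leq L\|\cdot\|_t$ for $0\leq t<N$. Let $P\subset V$ be a finite set with a total order $\prec$. In the application $P$ will consist of the returns of an orbit near $p$, ordered by time, and we will have $\|x\|_t=\|Df^t(p)x\|$.

\begin{definition}\label{Def:closing}
Let $0<\eps\leq1/2$. An {\em $\eps$-closing} of $P$ consists of two points $a\prec b$ of $P$ and, for each $z$ in $P_{ab}:=\{z\in P \ ; \ a\prec z\preceq b\}$, a {\em path} $\gamma_z(0),\dots,\gamma_z(N+1)$ in $V$, whose {\em steps} $\Delta_z(t):=\gamma_z(t+1)-\gamma_z(t)$ satisfy:
\begin{enumerate}[(C1)]
\item $\gamma_z(0)=\gamma_z(N+1)=z$ for $z\neq b$, while $\gamma_b(0)=b$ and $\gamma_b(N+1)=a$;
\item for each $t$, all the steps $\Delta_z(t)$ are multiples of one vector;
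\item $\|\Delta_z(t)-\Delta_{z'}(t)\|_t\leq\eps\,\|\gamma_z(t)-\gamma_{z'}(t)\|_t$ for all $z,z'\in P_{ab}$ and $0\leq t\leq N$.
\end{enumerate}
\end{definition}

So $b$ is taken to $a$, and the points in between may move provided that they come back. We say that $z$ {\em moves at time $t$} if $\Delta_z(t)\neq0$. Multiplying each norm by its own positive constant does not affect the definition. We call $P$ {\em separated} if $\|z-z'\|_t\geq1$ for all $t$ and all distinct $z,z'\in P$. The next lemma is a form of Pugh's spreading argument.

\begin{lemma}\label{Lem:spread}
Let $P$ be separated, and let $z,z'\in P$ be distinct points such that $z'-z=\sum_{t=0}^Nu_t$ with $\|u_t\|_t\leq\eps^2/2$. Then $P$ has an $\eps$-closing with only one non-constant path. This path starts at $z$ or at $z'$, and its step at time $t$ has $\|\cdot\|_t$-norm at most $1$.
\end{lemma}
\begin{proof}
By symmetry assume that $z'\prec z$. Let $b:=z$ and $y_t:=b+\sum_{s<t}u_s$. Let $t_0$ be the first time at which $\|y_{t_0}-a\|_{t_0}\leq\eps/2$ for some $a\prec b$; it exists because $t_0=N$ and $a=z'$ qualify. Put $\gamma_b(t):=y_t$ for $t\leq t_0$ and $\gamma_b(t):=a$ for $t>t_0$, and keep the other paths constant. At a time $t<t_0$ the step has norm at most $\eps^2/2$ and the other paths are at distance more than $\eps/2$. At time $t_0$ the step has norm at most $\eps/2$ and the other paths are at distance at least $1-\eps/2\geq1/2$. This gives (C3).
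\end{proof}

\section{Closing a separated set in any dimension}\label{Sec:finite}

The following result is the core of the paper.

\begin{theorem}\label{The:finite}
For all $K\geq2$ and $0<\eps\leq1/2$ there exist $N\in\NN$ and $\Gamma\geq1$ with the following property. Let $|\cdot|_0,\dots,|\cdot|_N$ be $K$-regular norms on a vector space $V$, and let $P\subset V$ be a separated finite ordered set. Suppose that for each $t$ we have marked two distinct points of $P$ at $|\cdot|_t$-distance at most $2$. Then $P$ has an $\eps$-closing all of whose non-constant paths stay within $|\cdot|_0$-distance $\Gamma$ of one marked point.
\end{theorem}

The proof occupies this whole section. We first fix the constants, in the order in which they depend on each other. The letters $m,n,n_1,k_0,D,B,J$ stand for positive integers.
\begin{enumerate}[--]
\item $R:=2/\eps$ and $\theta:=\eps^2/2$; $m$ satisfies $4R/m\leq\eps\theta$; $\lambda:=2^{1/m}$ and $C:=(K\lambda)^m$.
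\item $n$ satisfies $C\lambda^{-n}\leq1/2$; $R_1:=8R(K^n+1)$; and $n_1\geq n$ satisfies $R_1C\lambda^{-n_1}\leq1$.
\item $\beta:=\frac12\log(1+\eps)$; and $k_0\geq\max\{2n,n_1\}$ and $D\geq2$ are so large that, for every $k\geq k_0$,
\begin{equation}\label{eq:constants}
\eps(1+\eps)^{k-1}\exp(-\beta k)\geq2R\qquad\text{and}\qquad 2kR(2K^2)^k\cdot C\lambda^{-(D-1)k}\leq\eps/4.
\end{equation}
\item $\beta B\geq2D(\beta+2\log K)$ and $\beta J\geq8\log K$. Finally, $N:=B^Jk_0$.
\end{enumerate}
We call a quantity {\em controlled} if it is bounded in terms of $K$ and $\eps$. The $N+1$ norms are equivalent with controlled constants. So, to obtain $\Gamma$, it suffices that the steps be controlled and that the points that move start at a controlled distance from one marked point. We distinguish two cases, according to whether or not the following {\em expansivity} condition holds:
\begin{equation}\label{eq:expansive}
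\max_{|s-t|\leq m}|v|_s>2|v|_t\qquad\text{for every }v\in V\setminus\{0\}\text{ and every }m\leq t\leq N-m.
\end{equation}

\subsection{The non-expansive case}

If \eqref{eq:expansive} fails, there are $v$ and $m\leq t\leq N-m$ with $|v|_t=1$ and $|v|_s\leq2$ for $|s-t|\leq m$. Let $a\prec b$ be the points marked for the time $t$, and let $Q:=\{z\in P\setminus\{b\} \ ; \ |z-b|_t<R\}$. There are two possibilities:
\begin{enumerate}[--]
\item \textbf{Case 1: $|z+cv-z'|_s\leq\theta$ for some $z\in Q$, $z'\in P\setminus\{z\}$, $c\in[0,2R]$ and $|s-t|\leq m$}. Put $u_s:=z'-z-cv$, put $u_i:=cv/(2m)$ for the other $2m$ times $i$ with $|i-t|\leq m$, and put $u_i:=0$ otherwise. Since $2R/m\leq\theta$, Lemma~\ref{Lem:spread} applies. Both $z$ and $z'$ are at a controlled distance from $b$.

\item \textbf{Case 2: there are no such $z,z',c,s$}. Move all the points of $Q\cap P_{ab}$ by $2Rv/m$ at each of the times $t-m,\dots,t-1$. Move $b$ to $a$ at time $t$. Then move all the points of $Q\cap P_{ab}$ by $-2Rv/m$ at each of the times $t+1,\dots,t+m$.

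At a time $s\neq t$ the moving points share a common step, of norm at most $4R/m\leq\eps\theta$. Every other path sits at a point of $P\setminus(Q\cap P_{ab})$, which by assumption is at distance more than $\theta$ from them. At time $t$ the step of $b$ has norm at most $2=\eps R$, and all the other paths are at distance at least $R$ from $b$. So this is an $\eps$-closing as required.
\end{enumerate}

\subsection{The expansive case: finding a slow stable vector}

From now on we assume \eqref{eq:expansive}. As is usual for expansive systems, it implies exponential estimates:

\begin{fact}\label{Fact:V}
If $0\leq s\leq t\leq s'\leq N$ and $v\in V$, then $|v|_t\leq C\max\{\lambda^{s-t}|v|_s\,,\ \lambda^{t-s'}|v|_{s'}\}$.
\end{fact}
\begin{proof}
For $v\neq0$ and $s\leq i\leq s'$ let $w_i:=\max\{\lambda^{s-i}|v|_s,\lambda^{i-s'}|v|_{s'}\}$. In $m$ steps $w_i$ changes by a factor of at most $2$. Hence, by \eqref{eq:expansive}, the quotient $|v|_i/w_i$ can only attain its maximum at distance less than $m$ from $s$ or from $s'$. At these two times it is at most $1$, and in each step it changes by a factor of at most $K\lambda$.
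\end{proof}

We call a vector $v\neq0$ {\em $t$-stable} if $|v|_t\leq C\lambda^{s-t}|v|_s$ for all $0\leq s\leq t$. We have two rules:
\begin{enumerate}[(S1)]
\item If $|v|_t>C\lambda^{t-s'}|v|_{s'}$ for some $s'\geq t$, then $v$ is $t$-stable. This follows from Fact~\ref{Fact:V}.
\item If $v$ is $T$-stable and $t\leq T-n$, then $v$ is $t$-stable. Indeed, $|v|_T\leq|v|_t/2$, so (S1) applies with $s'=T$.
\end{enumerate}
For $n_1\leq t\leq N$ let $\Sc_t$ be the set of $(t-n_1)$-stable vectors.

\begin{fact}\label{Fact:pairs}
Let $u$ be the difference of two distinct points of $P$ and let $t\geq n_1$. Then $u\in\Sc_t$ in each of the following situations:
\begin{enumerate}[{\em(a)}]
\item $|u|_t<R_1$;
\item $|u-cv|_t\leq4R$ for some $c\in\RR$ and some $(t+n)$-stable vector $v$ with $|v|_t=1$.
\end{enumerate}
\end{fact}
\begin{proof}
In (a) we have $|u|_{t-n_1}\geq1>C\lambda^{-n_1}|u|_t$ because $P$ is separated, and (S1) applies. In (b) we may therefore assume that $|u|_t\geq R_1$. Since $|v|_{t+n}\leq1/2$ and $|c|\leq|u|_t+4R$,
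\[
|u|_{t+n}\leq\tfrac12|c|+4RK^n\leq\tfrac12|u|_t+\tfrac12R_1\leq|u|_t.
\]
So $u$ is $t$-stable by (S1), and $u\in\Sc_t$ by (S2).
\end{proof}

We now look for a vector which, on some block of time, contracts almost as slowly as any stable vector, and which keeps contracting for a much longer time afterwards.

\begin{fact}\label{Fact:slow}
There are integers $k\geq k_0$, $t\geq k$ and $T\geq t+(D-1)k$, with $T\leq N$, and a $T$-stable vector $v$ with $|v|_t=1$, such that
\begin{equation}\label{eq:slow}
|u|_{t-k}\geq\exp(-\beta k)\,|v|_{t-k}\,|u|_t\qquad\text{for every }u\in\Sc_t.
\end{equation}
\end{fact}
\begin{proof}
For $k_0\leq k\leq N$ let
\[
\alpha(k):=\inf\left\{\frac1k\log\frac{|u|_{t-k}}{|u|_t} \ ; \ k\leq t\leq N,\ u\in\Sc_t\right\}.
\]
Each $\Sc_t$ contains the difference of a marked pair by Fact~\ref{Fact:pairs}(a), so $|\alpha(k)|\leq\log K$. By the choice of $J$ there is $k=B^jk_0$, with $0\leq j<J$, such that $\alpha(Bk)\leq\alpha(k)+\beta/4$. Choose $T_0\geq Bk$ and $v\in\Sc_{T_0}$ with $\frac1{Bk}\log(|v|_{T_0-Bk}/|v|_{T_0})\leq\alpha(k)+\beta/2$. The $B$ numbers
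\[
x_i:=\frac1k\log\frac{|v|_{T_0-(i+1)k}}{|v|_{T_0-ik}}-\alpha(k),\qquad0\leq i<B,
\]
are at least $-2\log K$, and their sum is at most $\beta B/2$. If $x_i>\beta$ for all $i\geq D$, the sum would exceed $\beta(B-D)-2D\log K\geq\beta B/2$. So $x_i\leq\beta$ for some $i\geq D$. Take $t:=T_0-ik$ and $T:=T_0-n_1$, and normalize $v$. Then \eqref{eq:slow} follows from $x_i\leq\beta$ and the definition of $\alpha(k)$.
\end{proof}

\subsection{The expansive case: emptying a ball}

Fix $k,t,T,v$ as in Fact~\ref{Fact:slow}. Since $T\geq t+2n$, the vector $v$ is $(t+n)$-stable by (S2). Let $a\prec b$ be the points marked for the time $t$. After a translation, $b=0$. We will move the other points along $v$ so that, at time $t$, none of them is within distance $R$ of $b$. Write
\[
[x]_s:=|x|_s/|v|_s,\qquad E:=(1+\eps)^{k-1},\qquad\rho:=2R(2K^2)^k.
\]
If $\psi:V\longrightarrow\RR$ is $\eps$-Lipschitz for $[\cdot]_s$, then the map $x\longmapsto\psi(x)v$ is $\eps$-Lipschitz for $|\cdot|_s$.

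\medskip\noindent\textbf{Step 1: an amplifier}. For $t-k<s<t$ the Hahn--Banach theorem gives a linear functional $\eta_s$ with $\eta_s(v)=1$ and $|\eta_s(x)|\leq[x]_s$. Let $\psi_s(x)$ be the truncation of $\eta_s(x)$ to the interval of centre $0$ and radius $\max\{0,\rho-[x]_s\}$. Then $\psi_s$ is $1$-Lipschitz for $[\cdot]_s$ and bounded by $\rho$. It vanishes when $[x]_s\geq\rho$, and it equals $\eta_s$ when $[x]_s\leq\rho/2$. Define
\[
H_s(x):=x+\eps\eta_s(x)v,\qquad h_s(x):=x+\eps\psi_s(x)v,
\]
and let $H:=H_{t-1}\circ\dots\circ H_{t-k+1}$ and $h:=h_{t-1}\circ\dots\circ h_{t-k+1}$. The map $H$ is linear, $Hv=Ev$, and $Hx-x\in\RR v$ for every $x$. The map $h$ is injective, because each $h_s-I$ is $\eps$-Lipschitz for $|\cdot|_s$.

Each $H_s$ is invertible, with $[H_s^{-1}x]_s\leq2[x]_s\leq2K^2[x]_{s+1}$. Hence, if $|y|_t<R$, the successive preimages of $y$ under $H_{t-1},\dots,H_{t-k+1}$ lie in the sets $\{[x]_s\leq\rho/2\}$, where $h_s=H_s$. This gives $h(H^{-1}y)=y$, and by injectivity
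\begin{equation}\label{eq:linear}
|h(x)|_t<R\quad\Longrightarrow\quad h(x)=Hx.
\end{equation}

\noindent\textbf{Step 2: a small kick}. Let $Q:=\{z\in P\setminus\{0\} \ ; \ |Hz|_t<R\}$ and
\[
\psi(x):=\max\Big\{0\,,\ \frac{2R}{E}-\eps\min_{z\in Q}\,[x-z]_{t-k}\Big\},
\]
with $\psi:=0$ if $Q$ is empty. This function is $\eps$-Lipschitz for $[\cdot]_{t-k}$. It takes values in $[0,2R/E]$, and it equals $2R/E$ on $Q$.

\begin{fact}\label{Fact:empty}
We have $\psi(0)=0$, and $|h(z+\psi(z)v)|_t\geq R$ for every $z\in P\setminus\{0\}$.
\end{fact}
\begin{proof}
We first claim that $\psi(z)=0$ whenever $z\in P\setminus Q$ and $|Hz|_t<3R$; this includes $z=0$. Given $z'\in Q$, the vector $u:=z-z'$ satisfies $|Hu|_t<4R$ and $Hu-u\in\RR v$. So $u\in\Sc_t$ by Fact~\ref{Fact:pairs}(b). As $|u|_t\geq1$, inequalities \eqref{eq:slow} and \eqref{eq:constants} give $\eps[u]_{t-k}\geq\eps\exp(-\beta k)\geq2R/E$, which proves the claim.

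Now suppose that $z\in P\setminus\{0\}$ and that $y:=h(z+\psi(z)v)$ has $|y|_t<R$. By \eqref{eq:linear},
\[
y=Hz+E\psi(z)v,\qquad\text{with }0\leq E\psi(z)\leq2R.
\]
In particular $|Hz|_t<3R$. If $z\in Q$, then $E\psi(z)=2R$ and $|y|_t>R$. If $z\notin Q$, then $\psi(z)=0$ by the claim and $|y|_t=|Hz|_t\geq R$. Both alternatives are contradictory.
\end{proof}

\noindent\textbf{Step 3: the closing}. The points of $P_{ab}$ move as follows, and at no other time.
\begin{enumerate}[--]
\item At time $t-k$ we apply $x\longmapsto x+\psi(x)v$ to all of them, and at each time $t-k<s<t$ we apply $h_s$. Condition (C3) holds by the Lipschitz bounds above, and $b=0$ does not move.
\item At time $t$ we move $b$ to $a$. This step has norm at most $2=\eps R$, so (C3) holds by Fact~\ref{Fact:empty}.
\item Each $z\neq b$ is now at a point $z+c_zv$ with $|c_z|\leq k\rho$, and at time $T$ we move it back to $z$. Since $v$ is $T$-stable, \eqref{eq:constants} gives $|c_zv|_T\leq k\rho\,C\lambda^{-(D-1)k}\leq\eps/4$. So any two steps differ by at most $\eps/2$, while the paths are at mutual distance at least $1-\eps/2\geq1/2$. Thus (C3) holds again.
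\end{enumerate}
Conditions (C1) and (C2) are clear, and all the steps are controlled. A point other than $b$ can only start moving if it lies in the support of $\psi$ or of some $\psi_s$. These supports, like the set $Q$, are within a controlled distance of $b$. This proves Theorem~\ref{The:finite}.\qed

\section{The closing lemma}\label{Sec:closing}

To deduce Theorem~\ref{The:main} we must find a scale at which the returns of an orbit form a separated set, and then turn a closing into a smooth perturbation.

\subsection{Choosing the scale}

\begin{lemma}\label{Lem:scale}
For all $L\geq2$ and $0<\eps\leq1/2$ there exist $N\in\NN$ and $\Gamma_1\geq1$ with the following property. Let $\|\cdot\|_0,\dots,\|\cdot\|_N$ be $L$-regular norms on $V$, and let $P\subset V$ be a finite ordered set with at least two points in the ball $\{\|x\|_0\leq d\}$. Then there are $0<r\leq2d$ and an $\eps$-closing of $P$ in which every non-constant path $\gamma_z$ satisfies, for all $t$ and all $z'\in P\setminus\{z\}$,
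\[
\|\gamma_z(t)\|_0\leq\Gamma_1d,\qquad\|\Delta_z(t)\|_0\leq\Gamma_1r,\qquad\|z-z'\|_0\geq r.
\]
\end{lemma}
\begin{proof}
Take $N$ and $\Gamma$ from Theorem~\ref{The:finite} for $K:=L^2$, and let $\Theta:=\Gamma(1+2L^{2N}/\eps)$. For $\rho\geq d$ let $P(\rho):=\{z\in P \ ; \ \|z\|_0\leq\rho\}$, and let $\delta_t(\rho)$ be the least $\|\cdot\|_t$-distance between distinct points of $P(\rho)$. These numbers do not increase with $\rho$, and $L^{-1}\delta_t\leq\delta_{t+1}\leq L\delta_t$. Put $\rho_0:=d$ and $\rho_{j+1}:=\rho_j+\Theta\delta_0(\rho_j)$. Since $P$ is finite, there is a first index $i$ such that
\[
\delta_t(\rho_{i+1})\geq\tfrac12\delta_t(\rho_i)\qquad\text{for every }t.
\]
At each earlier stage the product $\prod_t\delta_t$ is at least halved, so $\delta_0(\rho_j)\leq2d\,L^{2N}2^{-j/(N+1)}$ for $j\leq i$. Summing a geometric series, $\rho_{i+1}/d$ is bounded in terms of $L$ and $\eps$.

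The norms $|\cdot|_t:=\|\cdot\|_t/\delta_t(\rho_{i+1})$ are $K$-regular, and the set $P':=P(\rho_{i+1})$ is separated for them. For each $t$ we mark a pair of points of $P(\rho_i)$ that realizes $\delta_t(\rho_i)$. Let $r:=\delta_0(\rho_{i+1})\leq2d$. Theorem~\ref{The:finite} gives an $\eps$-closing of $P'$ whose non-constant paths stay within $\|\cdot\|_0$-distance $\Gamma r$ of a point of $P(\rho_i)$. In the norm $\|\cdot\|_0$ their steps are at most $2\Gamma r$, and their distance to $P\setminus P'$ is at least $(\Theta-\Gamma)r=2\Gamma L^{2N}r/\eps$. Hence (C3) still holds after adding constant paths for the points of $P_{ab}\setminus P'$. The three estimates follow.
\end{proof}

\subsection{Building the perturbation}

\begin{proof}[Proof of Theorem~\ref{The:main}]
We may assume that $p=0$ and that $p$ is not periodic. Let $L\geq2$ bound $\|Df\|$ and $\|D(f^{-1})\|$, and let $0<\eps\leq1/2$. Since $\eps$ is arbitrary, for the first assertion it is enough to obtain $\|g-f\|_{C^1}\leq(2L+3)\eps$. Take $N$ and $\Gamma_1$ from Lemma~\ref{Lem:scale}. Put $A_t:=Df^t(0)$, so that the norms $\|x\|_t:=\|A_tx\|$ are $L$-regular. Let $\eta:=\eps/(6\Gamma_1(2L)^N)$. Choose an open ball $U$ of centre $0$ and radius $\rho$ such that $U,f(U),\dots,f^N(U)$ are pairwise disjoint and
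\begin{equation}\label{eq:almost}
\|f^t(x)-f^t(x')-A_t(x-x')\|\leq\eta\|x-x'\|\qquad\text{for }x,x'\in U\text{ and }0\leq t\leq N+1.
\end{equation}
In particular $\|f^t(x)-f^t(x')\|\geq\frac12\|x-x'\|_t$ for $t\leq N$. Finally let $d>0$ be small in terms of all the previous data, and in particular such that $\Gamma_1d<\min\{\eps,\rho/2\}$.

\medskip\noindent\textbf{Step 1: a periodic pseudo-orbit}. There are $x_0\in X$ and $l\geq1$ with $\|x_0\|,\|f^l(x_0)\|\leq d$. If $x_0$ is periodic we take $g=f$. Otherwise we apply Lemma~\ref{Lem:scale} to $P:=U\cap\{x_0,f(x_0),\dots,f^l(x_0)\}$, ordered by time. This gives a number $r$ and an $\eps$-closing, with endpoints $a\prec b$, whose paths lie in $U$.

Consider the orbit segment that goes from $f^{N+1}(a)$ to $f^N(b)$. For $0\leq t\leq N$, its points in $f^t(U)$ are exactly the points $f^t(z)$ with $z\in P_{ab}$. Replace each of them by $y_{z,t}:=f^t(\gamma_z(t))$, and call $F$ the resulting finite set. By (C3),
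\[
\|\gamma_z(t)-\gamma_{z'}(t)\|_t\geq(2L)^{-t}\|z-z'\|,
\]
so the points $y_{z,t}$ are distinct. Define $\xi:F\longrightarrow X$ by
\[
\xi(y_{z,t}):=f^{t+1}(\gamma_z(t+1))-f^{t+1}(\gamma_z(t)),
\]
and $\xi:=0$ on the rest of $F$. By (C1), the map $f+\xi$ permutes $F$ cyclically. Moreover $b=y_{b,0}\in F$ and $\|b\|\leq\Gamma_1d<\eps$. It remains to extend $\xi$ to a $C^1$-small map on $X$.

\medskip\noindent\textbf{Step 2: a Lipschitz extension}. Let $F_t$ be the set of points $y_{z,t}$ for which $\gamma_z$ is not constant. It is at distance at least $\rho':=L^{-N}\rho/2$ from the complement of $f^t(U)$. If $d$ is small, each point of $F_t$ is then at distance at least $r':=(2L)^{-N}r/2$ from all the other points of $F$. By (C2) and \eqref{eq:almost} we can write
\[
\xi=\sum_{t=0}^N\zeta_tv_t+\xi',\qquad\text{where}\quad\zeta_t(y_{z,t})\,v_t=A_{t+1}\Delta_z(t).
\]
Here $v_t$ is a unit vector, the function $\zeta_t:F\longrightarrow\RR$ vanishes outside $F_t$, and the remainder $\xi'$ vanishes outside $\bigcup_tF_t$ and satisfies $\|\xi'\|\leq\eta\Gamma_1r$. We have $|\zeta_t|\leq\mu:=L^{N+1}\Gamma_1r$, and $\mu<L\eps\rho'/2$ if $d$ is small. By (C3), the function $\zeta_t$ is $2L\eps$-Lipschitz on $F\cap f^t(U)$. By the bound on $\mu$, it is $2L\eps$-Lipschitz on all of $F$.

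Choose finitely many functionals of norm one such that the maximum $q$ of their absolute values agrees with the norm on $F-F$. Extend $\zeta_t$ to $X$ by McShane's formula $\min_{y\in F}\{\zeta_t(y)+2L\eps\,q(x-y)\}$, and truncate the result to the interval of centre $0$ and radius $\max\{0,\mu-2L\eps\dist_q(x,F_t)\}$. We obtain a function $\tilde\zeta_t$ that extends $\zeta_t$, is $2L\eps$-Lipschitz for $q$, and vanishes at $q$-distance $\rho'/4$ or more from $F_t$. Put
\[
\varphi_0(x):=\sum_{t=0}^N\tilde\zeta_t(x)v_t+\sum_{y\in F}\max\Big\{0\,,\ 1-\frac{3q(x-y)}{r'}\Big\}\,\xi'(y).
\]
Within each sum, the supports of the non-zero terms are at positive $q$-distance from each other. So the Lipschitz constant of $\varphi_0$ for $q$ is at most $2L\eps+3\eta\Gamma_1r/r'=(2L+1)\eps$. Also $\varphi_0=\xi$ on $F$, and $\sup\|\varphi_0\|\leq\eps/2$ if $d$ is small.

\medskip\noindent\textbf{Step 3: smoothing}. The map $\varphi_0$ has finite-dimensional range, and it factors through the finite-dimensional space $X/\ker q$, in which the points of $F$ are distinct. Convolution in that space gives $C^\infty$ maps that converge uniformly to $\varphi_0$ and obey the same Lipschitz bound. We restore the values on $F$ by adding fixed smooth bump functions on $X/\ker q$, one for each point of $F$, with vector coefficients that tend to $0$. Since $q\leq\|\cdot\|$, this gives a $C^\infty$ map $\varphi$ with finite-dimensional range, equal to $\xi$ on $F$, with $\|\varphi\|_{C^1}\leq(2L+3)\eps$. For small $\eps$ we have $g:=f+\varphi\in\Diff(X)$, and $b$ is periodic for $g$.

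For the last assertion consider the map $x\longmapsto g(x+b)-b$, for which $p=0$ is periodic. If $Df$ is uniformly continuous, its $C^1$ distance to $f$ tends to $0$ with $\|b\|$ and $\|\varphi\|_{C^1}$.
\end{proof}

\begin{remark}
Suppose that $X$ has a $C^1$ bump function with bounded derivative, as Hilbert spaces do. When $d\to0$ the neighbourhood $U$ stays fixed, $\sup\|\varphi\|$ can be taken to tend to $0$, and $F_t$ approaches $f^t(p)$. So we can multiply $\varphi$ by a fixed cut-off function and obtain a perturbation supported in $U\cup\dots\cup f^N(U)$. As in Pugh's theorem, $U$ is arbitrarily small; here $N$ depends only on $L$ and $\eps$.
\end{remark}

\section{The closing lemma is not enough}\label{Sec:density}

In finite dimensions a periodic orbit can be made hyperbolic, and hence persistent, and the general density theorem follows. We prove Theorem~\ref{The:density} by making this step impossible. Our map has a horseshoe with infinite-dimensional stable and unstable spaces, together with one extra symbol at which a weighted shift converts a stable direction into an unstable one. Each visit to that symbol imposes one more equation than there are unknowns. A blender allows us to solve one such equation robustly, but the countably many periodic itineraries generically fail to solve theirs.

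\subsection{The diffeomorphism}

Let $(e_j)_{j\in\ZZ}$ be the canonical basis of $\ell^2(\ZZ)$, and let $\Pi_j$ be the orthogonal projection onto the closed span of $\{e_i \ ; \ i<j\}$. Define
\[
Se_j:=e_{j+1},\qquad Ae_j:=\tfrac14e_j\ \ (j<0),\qquad Ae_0:=4e_0,\qquad Ae_j:=16e_j\ \ (j\geq1).
\]
The weighted shift $SA$ is expansive but not hyperbolic, as in \cite{EiHe}; it has no non-zero chain recurrent vector by \cite[Theorem~5.1]{LoPa}. Consider the alphabet $\Ac:=\{-4,-3,\dots,5\}$, and put
\[
M_a:=A\ \text{ and }\ v_a:=ae_0\quad\text{for }a\leq4,\qquad\qquad M_5:=SA\ \text{ and }\ v_5:=0.
\]
The orthogonal group of $\ell^2(\ZZ)$ is a connected Banach--Lie group \cite{Kui}, so it contains a smooth path $(O_s)_{0\leq s\leq1}$ from $I$ to $S$. Choose the following $C^\infty$ functions, with bounded derivatives of all orders:
\begin{enumerate}[--]
\item $\psi:\RR\longrightarrow\RR$, $v:\RR\longrightarrow\RR e_0$ and $\vartheta:\RR\longrightarrow[0,1]$, such that on each interval $|x-a|\leq1/4$ with $a\in\Ac$ we have $\psi(x)=x-a$, $v(x)=v_a$, and $\vartheta(x)=1$ or $0$ according as $a=5$ or not;
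\item $\chi:\RR\longrightarrow[0,1]$, with compact support and equal to $1$ on $[0,64^2]$;
\item a diffeomorphism $h$ of $\RR$ with $h(\tau)=\tau/100$ for $\tau\leq1$ and $h(\tau)=2\tau-7/2$ for $\tau\geq2$;
\item $\kappa:\RR\times\ell^2(\ZZ)\longrightarrow[0,5]$, with $\kappa(x,z)=0$ if $\dist(x,\Ac)\leq1/8$ and $\|z\|\leq3$, and with $\kappa(x,z)=5$ if $\dist(x,\Ac)\geq1/4$ or $\|z\|\geq4$.
\end{enumerate}
Let $X:=\RR^3\times\ell^2(\ZZ)$, with the norm $\max\{|x|,|y|,|\tau|,\|z\|\}$. It is isomorphic to $\ell^2$. Define
\[
f(x,y,\tau,z):=\Big(100\,\psi(x)-y\,,\ \ \frac{x}{100}\,,\ \ h(\tau)+\kappa(x,z)\,,\ \ O_{\vartheta(x)\chi(\|Az\|^2)}Az+v(x)\Big).
\]
Since each $O_s$ preserves the norm, we can solve successively for $x,y,z,\tau$, and we find that $f\in\Diff(X)$. If $|x-a|\leq1/4$ and $\|z\|\leq4$, the last coordinate of $f$ is $M_az+v_a$. The coordinate $\tau$ only serves to expel the orbits that leave this region. Fix $0<\eps\leq10^{-3}$ so small that
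\[
\Uc:=\{f+\varphi \ ; \ \|\varphi\|_{C^1}<\eps\}\subset\Diff(X),\qquad\text{and let}\qquad W:=\{|x-5|<1/4,\ \tau<1\}.
\]

\subsection{Itineraries}

Fix $g=f+\varphi\in\Uc$ and write $\varphi=(\varphi^x,\varphi^y,\varphi^\tau,\varphi^z)$. For $\omega\in\Ac^\ZZ$ consider the following system for a sequence of points $p_t=(x_t,y_t,\tau_t,z_t)$, $t\in\ZZ$:
\begin{equation}\label{eq:system}
\begin{cases}
x_t=\omega_t+\big(x_{t+1}+y_t-\varphi^x(p_t)\big)/100,\\[3pt]
y_t=x_{t-1}/100+\varphi^y(p_{t-1}),\\[3pt]
\tau_t=\tau_{t-1}/100+\varphi^\tau(p_{t-1}),\\[3pt]
z_t=\pi_t\big(M_{\omega_{t-1}}z_{t-1}+v_{\omega_{t-1}}+\varphi^z(p_{t-1})\big)+(I-\pi_t)M_{\omega_t}^{-1}\big(z_{t+1}-v_{\omega_t}-\varphi^z(p_t)\big).
\end{cases}
\end{equation}
We use two choices of the projections $\pi_t$, and we measure sequences by $\sup_t\|p_t\|/w_t$.
\begin{enumerate}[--]
\item In the {\em standard system}, $\omega$ is arbitrary and $\pi_t:=\Pi_0$ for all $t$. The weights are either $w_t=1$, or $w_t=2^{|t-s|}$ for a fixed $s$.
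\item In the {\em modified system} we require $\omega_t=0$ for $t<0$, $\omega_0=5$, and $\omega_t\leq4$ for $t>0$. We take $\pi_t:=\Pi_0$ and $w_t:=1$ for $t\leq0$, and we take $\pi_t:=\Pi_1$ and $w_t:=8^{t-1}$ for $t\geq1$.
\end{enumerate}
In both cases the definitions of $A$ and $S$ give
\begin{equation}\label{eq:norms}
\|\pi_tM_{\omega_{t-1}}\|\,w_{t-1}\leq\tfrac12w_t,\qquad\|(I-\pi_t)M_{\omega_t}^{-1}\|\,w_{t+1}\leq\tfrac12w_t,\qquad M_{\omega_t}\ker\pi_t\subset\ker\pi_{t+1}.
\end{equation}
The two terms in the equation for $z_t$ are orthogonal. So the right-hand side of \eqref{eq:system} is a contraction, with constant at most $1/\sqrt2+3\eps<3/4$. Next, the operators
\[
\Pi_0M_{\omega_{t-1}}=\Pi_0M_{\omega_{t-1}}\Pi_0\qquad\text{and}\qquad(I-\pi_t)M_{\omega_t}^{-1}=(I-\pi_t)M_{\omega_t}^{-1}(I-\pi_{t+1})
\]
have norm at most $1/4$. Hence the contraction preserves the bounds
\begin{equation}\label{eq:bounds}
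|x_t|\leq6,\qquad|y_t|,|\tau_t|\leq1/2,\qquad\|\Pi_0z_t\|\leq1/2,\qquad\|(I-\pi_t)z_t\|\leq2,
\end{equation}
and its unique fixed point satisfies them. For this fixed point, the error
\[
d_t:=z_{t+1}-M_{\omega_t}z_t-v_{\omega_t}-\varphi^z(p_t)\qquad\text{belongs to}\qquad\ker\pi_{t+1}\cap M_{\omega_t}(\operatorname{ran}\pi_t).
\]
This intersection is $\RR e_0$ in the standard system when $\omega_t=5$, and it is $\{0\}$ in every other case.

Let $(p^\omega_t)_t$ be the bounded solution of the standard system. It satisfies $|x_t-\omega_t|\leq1/8$ and $\|z_t\|\leq3$, so $\kappa$ vanishes along it. Therefore
\[
p^\omega_{t+1}=g(p^\omega_t)+(0,0,0,J_t(\omega,g)e_0),\qquad\text{where }J_t(\omega,g)=0\text{ unless }\omega_t=5.
\]
The number $J_t(\omega,g)$ depends continuously on $g$. By uniqueness, shifting $\omega$ shifts the sequence $(p_t^\omega)_t$. Using the weights $2^{|t-s|}$ we also obtain a constant $C_0$ such that
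\begin{equation}\label{eq:holder}
\|p_s^\omega-p_s^{\omega'}\|\leq C_02^{-n}\qquad\text{whenever }\omega_t=\omega_t'\text{ for }|t-s|\leq n.
\end{equation}

\subsection{Non-wandering points are robust}

\begin{fact}\label{Fact:blender}
There is $\omega\in\Ac^\ZZ$, with $\omega_t=5$ only for $t=0$, such that $(p_t^\omega)_t$ is an orbit of $g$.
\end{fact}
\begin{proof}
We use the modified system, for which every $d_t$ is zero. For $t\geq1$ let $c_t(\omega):=\langle z_t,e_0\rangle$. These are the only coordinates not bounded by \eqref{eq:bounds}. They satisfy
\[
|c_1|\leq1/8+\eps\qquad\text{and}\qquad|c_{t+1}-4c_t-\omega_t|\leq\eps.
\]
Suppose that $\omega$ and $\omega'$ agree for $t<n$, where $n\geq1$. The right-hand sides of their systems then differ by at most $8/w_n$ in the weighted norm, so their solutions differ by at most $32/w_n$. Let $\delta:=\sup_{t\leq n}\|\pi_t(z_t-z'_t)\|/w_t$. The last equation in \eqref{eq:system}, together with \eqref{eq:norms}, gives $\delta\leq\delta/2+32\eps/w_n$. Hence
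\begin{equation}\label{eq:feedback}
|c_n(\omega)-c_n(\omega')|\leq64\eps.
\end{equation}
Let $\omega^1$ be the sequence that vanishes except at $t=0$. Given $\omega^n$ with $|c_n(\omega^n)|\leq1$, define $\omega^{n+1}$ by replacing the $n$-th entry of $\omega^n$ with an integer nearest to $-4c_n(\omega^n)$. This integer lies in $\{-4,\dots,4\}$, and by \eqref{eq:feedback},
\[
|c_{n+1}(\omega^{n+1})|\leq1/2+256\eps+\eps\leq1.
\]
The limit sequence $\omega$ satisfies $|c_n(\omega)|\leq1+64\eps$ for all $n$, again by \eqref{eq:feedback}. So its solution is bounded. Since all the $d_t$ vanish, it also solves the standard system. It is therefore $(p_t^\omega)_t$, and all the $J_t(\omega,g)$ are zero.
\end{proof}

Take this $\omega$ and let $p:=p_0^\omega\in W$. By \eqref{eq:holder} the map $\omega'\longmapsto p_0^{\omega'}$ is continuous on the compact space $\Ac^\ZZ$. Its image contains the orbit of $p$, which is thus relatively compact. For $n\geq2$ define $\omega'_t:=\omega_t$ for $t<n$ and $\omega'_t:=\omega_{t-2n}$ for $t\geq n$. The symbol $5$ appears only at the times $0$ and $2n$, so $g^{2n-1}(p_1^{\omega'})=p_{2n}^{\omega'}$. By \eqref{eq:holder}, both $g^{-1}(p_1^{\omega'})$ and $p_{2n}^{\omega'}$ tend to $p$ as $n\to\infty$. Hence $p$ is non-wandering, which proves statement (a) of Theorem~\ref{The:density}. The density in statement (b) now follows from Theorem~\ref{The:main}.

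\subsection{Periodic points are exceptional}

\begin{fact}\label{Fact:periodic}
If $g$ has a periodic point in $W$, then $J_0(\omega,g)=0$ for some periodic $\omega$ with $\omega_0=5$.
\end{fact}
\begin{proof}
Let $(p_t)_t$ be a periodic orbit with $p_0\in W$. We have $\tau_{t+1}\geq h(\tau_t)+\kappa(x_t,z_t)-\eps$. The right-hand side exceeds $\tau_t$ if $\tau_t\geq4$, so $\max_t\tau_t<4$. Also $\min_t\tau_t\geq h(\min_t\tau_t)-\eps$, so $\min_t\tau_t\geq-1/2$. These two bounds force $\kappa(x_t,z_t)<5$ for all $t$. Thus $\|z_t\|<4$ and $|x_t-\omega_t|<1/4$ for a periodic sequence $\omega\in\Ac^\ZZ$ with $\omega_0=5$.

It follows that the equations for $x_t$, $y_t$ and $z_t$ in the standard system hold. Taking maxima over $t$ in them, we obtain $|x_t-\omega_t|\leq1/8$, $\|\Pi_0z_t\|\leq1/2$ and $\|(I-\Pi_0)z_t\|\leq2$. So $\kappa$ vanishes along the orbit. Since $\tau_0<1$, we get by induction that $\tau_t<1$ for all $t$, and the equation for $\tau_t$ holds too. By uniqueness $p_t=p_t^\omega$, and therefore $J_0(\omega,g)=0$.
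\end{proof}

There are countably many periodic sequences $\omega$ with $\omega_0=5$, and for each of them the set
\[
Z_\omega:=\{g\in\Uc \ ; \ J_0(\omega,g)=0\}
\]
is closed in $\Uc$. Given $g\in\Uc$ and a small $c\in\RR$, let $g_c:=g+c\,(0,0,0,\vartheta(x)e_0)$. Since $\Pi_0e_0=0$ and $(I-\Pi_0)M_5^{-1}e_0=0$, the sequence $(p_t^\omega)_t$ of $g$ also solves the standard system of $g_c$. Hence
\[
J_0(\omega,g_c)=J_0(\omega,g)-c,
\]
and $Z_\omega$ has empty interior. By Fact~\ref{Fact:periodic}, the maps with a periodic point in $W$ form a meagre set. This completes the proof of Theorem~\ref{The:density}.\qed

\medskip
The maps $f$ and $g_c-g$ are $C^\infty$, so the same argument shows that the general density theorem also fails in the uniform $C^r$ topology for every $r\geq1$. We end with two questions that our methods leave open. The first one asks for a counterpart of the connecting lemma for pseudo-orbits of \cite{BoCr}; the proof of Theorem~\ref{The:finite} treats only one jump at a time.

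\begin{problem}
Does Theorem~\ref{The:main} remain true if $p$ is only assumed to be chain recurrent?
\end{problem}

\begin{problem}
Does the general density theorem fail in every infinite-dimensional Banach space?
\end{problem}

\end{document}
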